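\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\dv}{\mathsf v}
\newcommand{\dw}{\mathsf w}
\newcommand{\bT}{\mathsf T}
\newcommand{\sF}{\mathsf F}
\newcommand{\sB}{\mathsf B}
\newcommand{\se}{\mathsf e}
\newcommand{\sD}{\mathsf D}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\GZ}{\mathscr H}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fl}{\mathfrak l}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\la}{\lambda}
\newcommand{\git}{/\!\!/}
\newcommand{\rat}{\mathrm{rat}}
\newcommand{\PSZ}{\mathrm{PSZ}}
\DeclareMathOperator{\GrTr}{GrTr}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
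\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{maintheorem}{Theorem}

\title{The quantum Hikita isomorphism across the K\"ahler discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a global form of the quantum Hikita conjecture for every quiver gauge theory. Once $\hbar$ is inverted, the uncompleted $D$-module of graded traces on the quantized Coulomb branch is isomorphic to an algebraic model of the quasimap quantum $D$-module, singular divisors included. The main theorem of Dinkins, Karpov and Krylov is a special case of our result at the origin. As an application, we classify and count the twisted traces for every twist and every quantization parameter.
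\end{abstract}

\tableofcontents

\section{Introduction}

The quantum Hikita conjecture compares two $D$-modules, either formally at the origin of the K\"ahler parameter space or away from their singular divisors. In this paper we compare them on the whole space.

\subsection{The quantum Hikita conjecture}

Let $\Gamma$ be a finite quiver with vertex set $I$; loops and multiple arrows are allowed. For $\dv,\dw\in\mathbb N^I$, let $X=X(\dv,\dw)$ be the Nakajima variety for the stability $\theta=(1,\dots,1)$, and let $\cA=\bigoplus_{d\in\Z^I}\cA^d$ be the quantized Coulomb branch of \cite{BFN}. The ring $\GZ$ of descendants for $X$ is a commutative subalgebra of $\cA^0$. Kamnitzer, McBreen and Proudfoot \cite{KMP} introduced the $D$-module
\[
\GrTr^{\rat}(\cA)=\cA^0[z]\big/\big\langle ab-z^d\,ba\ :\ a\in\cA^{-d},\ b\in\cA^{d},\ d\in\mathbb N^I\big\rangle ,
\]
where $z=(z_i)_{i\in I}$ and the brackets denote the $\C[z]$-span. Write $\GrTr(\cA)$ for its completion at $\fm=(z_i)_{i\in I}$.

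The refined conjecture of Dinkins, Karpov and Krylov \cite{DKK} says that $\GrTr(\cA)$ and the $q=2\hbar$ specialization of the quasimap quantum $D$-module $Q^{\PSZ}$ are the same quotient of $\GZ[[z]]$. Their main result \cite[Theorem 2]{DKK} proves this for ADE quivers with minuscule framing and for the Jordan quiver. Their method needs isolated torus fixed points.

Since then, the classical Hikita conjecture has been proved for all quivers in the preprint \cite{OAI}. Varagnolo and Vasserot \cite{VV} deduce its quantized form, which is the fiber at $z=0$, from the classical dimension bound. Botta and Tamagni \cite{BT} construct $\cA$-modules from quasimaps.

Completion at $z=0$ discards the divisors $z^\beta=1$, where $\beta$ is a root of $\Gamma$. These divisors matter: ordinary traces on $\cA$, for example, live at $z=1$. The uncompleted module with $\hbar$ inverted is proposed for further study in \cite[\S1.6.4]{DKK}.

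\subsection{A global quantum $D$-module}

Let $\cS=\bigoplus_d\cS_d$ be the preprojective cohomological Hall algebra of $\Gamma$. Let $\cN_\dv$ be the equivariant Borel--Moore homology of the stack $[\mu^{-1}(0)/G_\dv]\supset X$, and let $\se\in\cN_\dv$ be the virtual class. Both $\cS_d$ and $\cN_\dv$ are spaces of symmetric polynomials in Chern roots $x$, and $\cN=\bigoplus_\dv\cN_\dv$ is an $\cS$-bimodule. Put $(Sa)(x)=a(x+q)$ and define
\begin{equation}\label{eq:Q}
Q^{\rat}=\cN_\dv[q,z]\big/\big\langle m\star a-z^d\,Sa\star m\ :\ a\in\cS_d,\ m\in\cN_{\dv-d}\big\rangle .
\end{equation}
The operators $\nabla_i=qz_i\partial_{z_i}+c_1(\mathcal V_i)$ preserve the relations, so $Q^{\rat}$ is a $D$-module.

\begin{proposition}\label{prop:Q}
(a) The map $\tau\mapsto\tau\se$ identifies the $\fm$-adic completion of $Q^{\rat}$ with $Q^{\PSZ}$, as quotients of $\GZ[q][[z]]$.

(b) Away from the divisors $z^\beta=1$, where $\beta\leqslant\dv$ is a positive root of $\Gamma$, the module $Q^{\rat}$ is a trivial bundle with fiber $H^*_\bT(X)[q]$. There are endomorphisms $C_i,\Omega_\beta$ of $H^*_\bT(X)$ such that
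\[
\nabla_i=qz_i\partial_{z_i}+C_i+\sum_\beta\frac{\beta_i}{1-z^\beta}\,\Omega_\beta .
\]
\end{proposition}

The connection has the shape found by Maulik and Okounkov \cite{MO} in Gromov--Witten theory. The relations \eqref{eq:Q} extend it across its poles, and our main result says that the Coulomb branch sees exactly this extension.

\begin{maintheorem}\label{thm:global}
Let $\Gamma,\dv,\dw$ be arbitrary.

(a) The natural maps
\[
Q^{\rat}_{q=2\hbar}[\hbar^{-1}]\longleftarrow\GZ[\hbar^{-1}][z]\longrightarrow\GrTr^{\rat}(\cA)[\hbar^{-1}]
\]
are surjective and have the same kernel. In particular, the two $D$-modules are isomorphic on all of $\operatorname{Spec}\C[z]$.

(b) After completion at $z=0$, the same holds without inverting $\hbar$.
\end{maintheorem}

Part (b), which contains \cite[Theorem 2]{DKK}, is a step in the proof of part (a). Inverting $\hbar$ in (a) is necessary. Indeed, the fiber of $\GrTr^{\rat}(\cA)$ at $\hbar=0$, $z=1$ is $\cA^0/\hbar$, which has infinite rank over $\GZ/\hbar$ when $G_\dv$ is nonabelian.

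\subsection{Twisted traces}

Let $\cA_f$ be the specialization of $\cA$ at $2\hbar=1$ and at an arbitrary complex flavor parameter $f$. For $t\in(\C^\times)^I$, a \emph{$t$-twisted trace} \cite{ES} is a functional on $\cA_f$ with $\operatorname{Tr}(ab)=t^d\operatorname{Tr}(ba)$ for all $a\in\cA_f^{-d}$, $d\in\Z^I$, and all $b$.

Let $\fn=\bigoplus_\beta\fn_\beta\subset\cS$ be the BPS Lie algebra. The rank of $\fn_\beta$ is the value $A_\beta(1)$ of the Kac polynomial, and $\fn$ acts on the sum of the spaces $\sB_\dv\simeq H^*_\bT(X(\dv,\dw))$. Let $(\,,)$ be the symmetrized Euler form. Below, everything is specialized at the same parameters as $\cA_f$.

\begin{maintheorem}\label{thm:traces}
For all $\Gamma,\dv,\dw$, all $f$ and all $t$, the space of $t$-twisted traces on $\cA_f$ is canonically dual to
\[
\sB_\dv\Big/\sum_{t^\beta=1}\fn_\beta\cdot\sB_{\dv-\beta}\ =\ \coker\Big(\sum_{t^\beta=1}\Omega_\beta\Big).
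\]
It is zero if $X=\varnothing$, or if some positive real root $\beta$ has $t^\beta=1$ and $(\beta,\dv)>\beta\cdot\dw$. Otherwise its dimension is the coefficient of $y^\dv$ in
\begin{equation}\label{eq:count}
\Big(\sum_{\dv'}\dim H^*\big(X(\dv',\dw)\big)\,y^{\dv'}\Big)\prod_{\beta>0,\ t^\beta=1}(1-y^\beta)^{A_\beta(1)} .
\end{equation}
In particular, the dimension does not depend on $f$.
\end{maintheorem}

For Kleinian singularities of type $A$ this count is in \cite{ES,EKRS}. At $t=1$, the quotient by the residue of the quantum connection is of the kind considered by McBreen and Proudfoot \cite{MP}.

\subsection{Approach}

We rely on Kirwan surjectivity \cite{MN}, on the PBW theorem for Hall algebras \cite{DM,Da}, and on the description of $\fn$ by Jindal and Negu\c t \cite{JN1,JN2}. We use the classical Hikita theorem \cite{OAI} once, as a dimension bound. These results are stated in Section \ref{sec:setup}.

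In Section \ref{sec:vertex} we show that the vertex function annihilates the relations \eqref{eq:Q}. They play the role of exact forms for the hypergeometric integrals of \cite{TV,AO}.

In Section \ref{sec:origin} we construct enough graded traces without using any $\cA$-modules. Our formula is a residue analogue of the sphere trace \cite{GO,Zh,Kl}. The conormal varieties used to prove its nondegeneracy also appear in \cite{VV}.

Section \ref{sec:global} passes from the formal statement to the global one. Both sides are cokernels of difference operators, so they can be compared along one affine Weyl orbit of weights at a time; compare \cite{We,Lo}. Extra framing cuts such an orbit down to a finite set, where the formal statement applies.

In Section \ref{sec:traces} we compute the fibers of $Q^{\rat}$ near $q=\infty$. We return to $q=2\hbar$ using a positivity statement, proved with a version of Kostant's Laplacian \cite{Ko}.

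\section{Coulomb branches and Hall algebras}\label{sec:setup}

\subsection{Quiver gauge theories}

Put $h=2\hbar$. Let $\widehat\Gamma$ be $\Gamma$ with an extra vertex $\infty$ and $\dw_i$ arrows $\infty\to i$, and let $\hat\dv=(\dv,1)$. Thus $(\beta,\hat\dv)=(\beta,\dv)-\beta\cdot\dw$ for $\beta\in\Z^I$. Let $\bN$ be the space of representations of $\widehat\Gamma$ of dimension $\hat\dv$, and let $\bM=\bN\oplus\bN^*$.

The group $G=G_\dv=\prod_{i\in I}GL_{\dv_i}$ has maximal torus $T$, Weyl group $W$, roots $\alpha$, and Chern roots $x_1,\dots,x_n$ colored by $I$. Put $\Delta=\prod_{\alpha>0}\alpha$. For $\la\in\Z^n$, let $|\la|\in\Z^I$ record the sum of its coordinates of each color, and let $\|\la\|$ be the sum of all coordinates.

The flavor torus $\sF$ scales each arrow $e$ of $\widehat\Gamma$ separately, with parameter $f_e$; our results for its subtori follow by specialization. Put $\bT=\sF\times\C^\times_\hbar$, so that $\GZ=\C[x]^W[f,h]$. The weights of $\bN$ are the forms $\chi=x_b-x_a+f_e$, where $e$ goes from the color of $a$ to the color of $b$, and $x_\infty=0$. The weights of $\bN^*$ are $-\chi-h$. This differs from \cite{DKK} by shifting the $f_e$ by multiples of $\hbar$. Our $z_i$ are the sign-modified variables of \cite[\S2.6]{DKK}, and completions are taken in the graded category, as there.

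A point of $\bM$ is stable if it is generated by the vertex $\infty$. Then $X=\mu^{-1}(0)^{\rm st}/G$ is a closed subvariety of $Y=\bM^{\rm st}/G$. The $\C[f,h]$-module $H^*_\bT(X)$ is free of rank $r=\dim H^*(X)=A_{\hat\dv}(1)$ \cite{Nak,CBV,Da}, and the Kirwan map $\GZ\to H^*_\bT(X)$ is surjective \cite{MN}.

\subsection{The Coulomb branch}

Let $\sD^\la g(x)=g(x+h\la)\sD^\la$. By \cite[\S\S5--6]{BFN} and \cite[\S2.1]{DKK}, $\cA$ is the algebra of difference operators generated by $\GZ$ and the operators
\[
M_{\omega,g}=\sum_{w\in W/W_\omega}w\left(g\,\frac{\prod_{\langle\chi,\omega\rangle<0}\chi}{\prod_{\langle\alpha,\omega\rangle>0}\alpha}\,\sD^\omega\right),\qquad \pm\omega\in\{0,1\}^n,\quad g\in\C[x]^{W_\omega}[f,h].
\]
This remains true after specializing flavor parameters. The degree of $\sD^\la$ is $|\la|$. By \cite[\S\S2.1, 2.7]{DKK},
\begin{equation}\label{eq:tri}
\cA^0=\GZ+\sum_{0\ne d\in\mathbb N^I}\cA^{-d}\cA^d,\qquad \GrTr(\cA)/(\fm,f,h)=\C[\mathcal M_C^\theta],
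\end{equation}
where $\mathcal M_C^\theta$ is the scheme of $\theta$-fixed points of the Coulomb branch.

\begin{theorem}[\cite{OAI}]\label{thm:hikita}
For all $\Gamma,\dv,\dw$ we have $\C[\mathcal M_C^\theta]\simeq H^*(X)$.
\end{theorem}

\begin{lemma}\label{lem:poles}
Set $h=1$ and let $a=\sum a_\la\sD^\la\in\cA$. Put
\[
e_\la=\prod_\chi\ \prod_{0\leqslant k<-\langle\chi,\la\rangle}(\chi-k).
\]
Then $a_\la/e_\la$ has at most simple poles along the hyperplanes $\alpha\in\Z$, and no other poles.
\end{lemma}

\begin{proof}
Since $e_{\la+\mu}$ divides $e_\la(x)e_\mu(x+\la)$, only the order of the poles needs proof. The operator $a$ maps $\GZ$ to polynomials. For $g_\mu\in\GZ$, replacing $a$ by $ag_\mu-g_\mu(x+\mu)a$ preserves this property and removes the term $\sD^\mu$. Hence
\[
a_\la\prod_{\mu\neq\la,\ a_\mu\ne0}\big(g_\mu(x+\la)-g_\mu(x+\mu)\big)
\]
is a polynomial. At a generic point of a hyperplane $\alpha=k$, at most one $\mu\ne\la$ has $x+\mu\in W(x+\la)$. For this $\mu$ take $g_\mu=\sum x_a^2$, which gives a factor of degree one. The other factors can be chosen not to vanish on the hyperplane.
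\end{proof}

\subsection{The Hall algebra}

Here we allow all dimension vectors $d$ of $\widehat\Gamma$ and keep the variables of color $\infty$. Put $\widehat\cS_d=H^{\mathrm{BM}}_{G_d\times\bT}(\mu_d^{-1}(0))$. Pushforward to $\bM_d$ is injective \cite{SV,Da}, so $\widehat\cS_d$ is the ideal of symmetric polynomials supported on $\mu_d^{-1}(0)$.

Split the variables as $x'\sqcup x''$, let $\omega$ be the indicator vector of $x'$, and put
\[
\zeta(x'|x'')=\zeta_\omega=\prod_{\langle\chi,\omega\rangle<0}\chi\prod_{\langle\chi,\omega\rangle>0}(\chi+h)\prod_{\langle\alpha,\omega\rangle>0}\frac{\alpha-h}{\alpha}.
\]
Thus $\zeta(x''|x')=\zeta_{-\omega}$. With the usual sign twist, the Hall product is
\[
a\star b=\sum a(x')\,b(x'')\,\zeta(x'|x''),
\]
summed over splittings, where $a$ corresponds to the subrepresentation. Let $u$ be the derivation given by multiplication by the sum of all variables. We need two facts about the BPS Lie algebra $\hat\fn\subset\widehat\cS$.

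\begin{itemize}
\item[(H1)] \cite{DM,Da,BD} The $\C[f,h]$-module $\hat\fn_d$ is free of rank $A_d(1)$. The perverse filtration $P_\bullet$ of $\widehat\cS$ is multiplicative, and $\gr\widehat\cS=\Sym(\hat\fn[u])$ as algebras, with $u^k\hat\fn$ in degree $2k+1$.
\item[(H2)] \cite[Corollary 1.3]{JN1}, \cite[Theorem 1.2]{JN2} Split the variables into $k\geqslant1$ nonempty groups $x^1,\dots,x^k$, and let $\nu$ be the number of weights $\chi$ joining different groups. An element $a\in\widehat\cS_d$ lies in $\hat\fn_d$ if and only if, for all such splittings,
\[
\deg_y a(x^1+y_1,\dots,x^k+y_k)\leqslant\nu+\tfrac{1-k}{2}.
\]
\end{itemize}
Fact (H2) is stated in \cite{JN1} over $\C(f,h)$. This is equivalent, because $\hat\fn$ is a direct summand of the free module $\widehat\cS$. By \cite{Kac}, $\hat\fn_d\neq0$ exactly when $d$ is a positive root, and the rank is one for real roots.

The conditions for $k\leqslant2$ imply, for all $k$, the stronger bound
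\begin{equation}\label{eq:PS}
\deg_y a(x^1+y_1,\dots,x^k+y_k)\leqslant\nu+1-k .
\end{equation}
Indeed, they say that this polynomial is translation invariant and is killed by $(\sum_{j\in J}\partial_{y_j})^{\nu_J}$ for all $\varnothing\neq J\subset\{1,\dots,k-1\}$, where $\nu_J$ counts the weights joining $J$ to its complement. By \cite[\S3]{PS}, the quotient of $\C[\partial_{y_1},\dots,\partial_{y_{k-1}}]$ by these powers vanishes above degree $\nu+1-k$.

\subsection{The cobracket}

For $a\in\widehat\cS_d$, put
\[
\mathsf r_y(a)=\sum_{d'+d''=d}\frac{a(x'+y,x'')}{\zeta(x'+y|x'')},
\]
expanded at $y=\infty$. For $a\in\hat\fn$, (H2) lets us define $\delta a$ by
\[
\mathsf r_y(a)=a\otimes1+1\otimes a+y^{-1}\delta a+O(y^{-2}).
\]
Let $\cS$ and $\fn$ be the parts of degree zero at $\infty$, and put $\sB_\dv=\hat\fn_{\hat\dv}$ and $\sB=\bigoplus_\dv\sB_\dv$. Write $|a|$ for the degree of $a$, put $a\wedge b=a\otimes b-b\otimes a$, and let $c_i=c_1(\mathcal V_i)$ be the sum of the variables of color $i$.

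\begin{lemma}\label{lem:cobracket}
We have $\delta(\hat\fn)\subset\Lambda^2\hat\fn$, and
\begin{equation}\label{eq:cocycle}
\delta[a,b]=\ad_a\delta b-\ad_b\delta a-h\,(|a|,|b|)\,a\wedge b .
\end{equation}
For $m\in\sB_\dv$ write $\delta m=\sum_j a_j\wedge m_j$ with homogeneous $a_j\in\fn$ and $m_j\in\sB$. Then
\begin{equation}\label{eq:ci}
C_im:=(c_i-\dv_ix_\infty)m-\sum_j|a_j|_i\;a_j\star m_j\quad\text{lies in }\sB_\dv .
\end{equation}
\end{lemma}

\begin{proof}
Restriction to block-diagonal representations and the K\"unneth formula give $\widehat\cS_d\subset\widehat\cS_{d'}\otimes\widehat\cS_{d''}$. Each factor is stable under translation of its variables, since scalars in the gauge group act trivially. Up to sign, a component of $\delta a$ is the coefficient of $y^{\nu-1}$ in $a(x'+y,x'')$, so it lies in $\widehat\cS\otimes\widehat\cS$. As a top coefficient, it is translation invariant in each factor. By \eqref{eq:PS} for $k=3$, it satisfies the condition for $k=2$ in each factor. So $\delta a\in\hat\fn\otimes\hat\fn$.

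Next,
\[
\zeta(x''|x'+y)\big/\zeta(x'+y|x'')=1+h\,(d',d'')\,y^{-1}+O(y^{-2}).
\]
Together with the translation invariance of $a$, this shows that $\delta a$ is antisymmetric. Substituted in the shuffle formula, it gives, for $a,b\in\hat\fn$,
\[
\mathsf r_y(a\star b)=\mathsf r_y(a)\mathsf r_y(b)+h\,(|a|,|b|)\,y^{-1}\,b\otimes a+O(y^{-2}),
\]
which implies \eqref{eq:cocycle}.

Finally, both terms in \eqref{eq:ci} are translation invariant. On proper splittings, $\mathsf r_y$ of each tends to $\sum_j|a_j|_i(a_j\otimes m_j+m_j\otimes a_j)$. So their difference satisfies (H2) for $k\leqslant2$, hence for all $k$.
\end{proof}

We define
\[
\Omega_\beta m=\sum_{|a_j|=\beta}[a_j,m_j].
\]
The module $\cN_\dv$ is $\widehat\cS_{\hat\dv}/x_\infty$, and $\se=(-h)^n\prod_\alpha(\alpha-h)$.

\begin{lemma}\label{lem:N}
The filtration $P_k\cN=P_k\cS\star\sB$ makes $\cN$ a filtered bimodule, and $\gr\cN=\gr\cS\otimes\sB$ with equal left and right actions. Restriction to $X$ gives isomorphisms
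\[
\sB_\dv\simeq(\cN/\cN\star\cS_{>0})_\dv\simeq H^*_\bT(X).
\]
\end{lemma}

\begin{proof}
By (H1), the part of $\gr\widehat\cS$ of degree one at $\infty$ is $\gr\cS\otimes\sB[u]$. Summing \eqref{eq:ci} over $i$ gives $um\equiv(n+1)x_\infty m$ modulo $P_2$ for $m\in\sB_\dv$. Multiplication by $x_\infty$ commutes with $u$ and with the actions of $\cS$. So on the associated graded it acts on $\sB_\dv[u]$ as $u/(n+1)$. This proves the first claim and the first isomorphism.

Classes in $\cN\star\cS_{>0}$ are supported on unstable points, and $\tau\se$ restricts to $\tau|_X$. By Kirwan surjectivity, $\sB_\dv\to H^*_\bT(X)$ is onto. Both modules are free of rank $r$.
\end{proof}

\section{Quantum $D$-module and vertex functions}\label{sec:vertex}

\subsection{The vertex as a functional on $Q^{\rat}$}

Put $(y)_k=\prod_{j=1}^k(y+jq)$ for $k\geqslant0$ and $(y)_k=\prod_{j=k+1}^0(y+jq)^{-1}$ for $k<0$. For $\la\in\Z^n$, let
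\[
I_\la(x)=\frac{\prod_\alpha(\alpha)_{\langle\alpha,\la\rangle}\,(\alpha-h-q)_{\langle\alpha,\la\rangle}}{\prod_\chi(-1)^{\langle\chi,\la\rangle}\,(\chi)_{\langle\chi,\la\rangle}\,(-\chi-h)_{-\langle\chi,\la\rangle}} .
\]
Checking each $\chi$ and each pair $\pm\alpha$ separately gives, for $\omega\in\{0,1\}^n$,
\begin{equation}\label{eq:I}
I_{\la+\omega}(x)=I_\la(x)\,I_\omega(x+q\la),\qquad I_\omega(x)=\frac{\zeta_\omega(x)}{\zeta_{-\omega}(x+q\omega)} .
\end{equation}
For $g\in\Delta^{-1}\C[x,f,h,q]$, define
\[
\mathbb V(g)=\sum_{\la\in\Z^n}z^{|\la|}\,\Delta(x)I_\la(x)\,g(x+q\la)\ \in\ H^*_{T\times\bT}(\bM^{\rm st})((q^{-1}))[[z]].
\]

To see that this makes sense, note that $\prod_\alpha(\alpha)_{\langle\alpha,\la\rangle}=\pm\Delta(x+q\la)/\Delta(x)$. So each term is a polynomial multiple of the Euler class of $\bM/\bM^{\la\geqslant0}$, divided by linear forms that involve $q$. If $\la\notin\mathbb N^n$, then $\bM^{\la\geqslant0}$ has no stable point and the term vanishes.

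\begin{lemma}\label{lem:vertex}
The map $\mathbb V$ annihilates the relations \eqref{eq:Q}. If $\iota\colon X\to Y$ is the inclusion and $V^{(\tau)}$ is the vertex with descendant $\tau$, then $\mathbb V(\tau\se)=\Delta\cdot\iota_*V^{(\tau)}$.
\end{lemma}

\begin{proof}
By \eqref{eq:I}, the term $\la+\omega$ of $\mathbb V\big(a(x')m(x'')\zeta_{-\omega}\big)$ is $z^{|\omega|}$ times the term $\la$ of $\mathbb V\big(a(x'+q)m(x'')\zeta_\omega\big)$. Summing over $\la$ and over splittings proves the first claim.

For the second we localize with respect to $\C^\times_q$, as in \cite[\S7.2]{Ok}. For dominant $\la$, the fixed quasimaps of splitting type $\la$ form the zero locus of the moment map in $(\bM^{\la\geqslant0})^{\rm st}/P_\la$, with obstruction bundle $\mathfrak g^{\la\geqslant0}$ twisted by the weight $-h$. Pushforward from this ambient space to $Y$ multiplies by $e(\bM/\bM^{\la\geqslant0})/e(\mathfrak g/\mathfrak p_\la)$ and sums over $W/W_\la$. Including the virtual normal bundle and the sign in $z$, we get
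\[
\iota_*V^{(\tau)}=\sum_{\la\in\Z^n} z^{|\la|}\,\tau(x+q\la)\,\se(x)\,
\frac{\prod_\alpha(\alpha)_{\langle\alpha,\la\rangle}(\alpha-h)_{\langle\alpha,\la\rangle}}{\prod_\chi(-1)^{\langle\chi,\la\rangle}(\chi)_{\langle\chi,\la\rangle}(-\chi-h)_{-\langle\chi,\la\rangle}} .
\]
Now apply $y\cdot(y)_k=(y+kq)\cdot(y-q)_k$ with $y=\alpha-h$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Q}}

The map $\iota_*$ is injective: a class in its kernel pairs to zero with all tautological classes, and the localized Poincar\'e pairing on the free module $H^*_\bT(X)$ is nondegenerate. Multiplication by $\Delta$ is injective on $H^*_\bT(Y)$, because $\Delta$ integrates to $\pm|W|$ along the flag bundle $\bM^{\rm st}/B\to Y$. So the constant term of $\mathbb V$ is injective on $\sB_\dv[q]$.

By Lemma \ref{lem:N}, $\sB_\dv$ generates $Q^{\rat}/\fm^N$ for each $N$. It follows that $Q^{\rat}/\fm^N=\sB_\dv[q,z]/\fm^N$ and that $\mathbb V$ is injective on this module. Hence $\GZ[q][[z]]$ surjects onto the completion of $Q^{\rat}$, with the same kernel as the vertex. The capped vertex differs from the vertex by an invertible operator, and $Q^{\PSZ}$ is the quotient by its kernel \cite[\S\S4.3, 4.5]{DKK}. This proves (a).

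Let $a\in u^k\fn_\beta$. Then $Sa\equiv a$ modulo lower filtration, so the relation attached to $a$ and $m$ has leading term $(1-z^\beta)\,a\star m$. By induction on the filtration, $\sB_\dv$ generates $Q^{\rat}$ once the $1-z^\beta$ are inverted. It generates freely by (a). For $a\in\fn_\beta$ we have $Sa=a$, so
\begin{equation}\label{eq:comm}
(1-z^\beta)\,a\star m=[a,m]\quad\text{in }Q^{\rat}.
\end{equation}
Together with \eqref{eq:ci}, this gives the formula in (b). \qed

\section{Graded traces near the origin}\label{sec:origin}

From now on we set $q=h=1$, unless stated otherwise.

\subsection{A residue formula}

For $\la\in\Z^n$, consider the Lagrangian subspace $L_\la=\bN^{\la\geqslant0}\oplus(\bN^*)^{\la>0}$ of $\bM$. Let $L_\la\git T$ be its GIT quotient for $\theta$. This is a smooth toric variety, and it is empty unless $\la\in\mathbb N^n$. The $T$-invariant monomials on $L_\la$ involve only coordinates of $\bN$, so the $\sF$-fixed locus is proper. Put
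\[
\int_\la g=(-1)^{\#\{\chi\,:\,\langle\chi,\la\rangle<0\}}\int_{L_\la\git T}g ,
\]
where the integral is $\sF$-equivariant. By localization, this is a $\C(f)$-linear combination of derivatives of $g$ at finitely many points $x$ that depend linearly on $f$. So it extends to a map from $\C[[x,f]]$ to $\K=\operatorname{Frac}\C[[f]]$.

Let $p$ be the product of those $\chi$ for which exactly one of $\langle\chi,\la\rangle$, $\langle\chi,\la'\rangle$ is negative. Then
\begin{equation}\label{eq:wall}
\int_\la pg=\int_{\la'}pg ,
\end{equation}
since both sides equal, with the same sign, the integral of $g$ over $(L_\la\cap L_{\la'})\git T$.

Let $\mathcal P$ be the space of rational functions with at most double poles along the hyperplanes $\alpha\in\Z$ and no other poles. For $\gamma\in\GZ$ and $\varphi\in\mathcal P$, define
\[
\Theta_\gamma(\varphi)=\sum_{\la}z^{|\la|}\int_\la\gamma(x)\,\Delta(x)^2\,\varphi(x+\la)\ \in\K[[z]].
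\]

\begin{lemma}\label{lem:traces}
The functional $a\mapsto\Theta_\gamma(a_0)$ on $\cA^0$ factors through $\GrTr^{\rat}(\cA)$. The functional $m\mapsto\Theta_\gamma(m/\se)$ on $\cN_\dv$ factors through $Q^{\rat}$. Both restrict to $\Theta_\gamma$ on $\GZ$.
\end{lemma}

\begin{proof}
Put $E_\mu=e_\mu(x)e_{-\mu}(x+\mu)$. This is the product of the forms $\chi-k$ for which exactly one of $k$ and $k+\langle\chi,\mu\rangle$ is negative. So $E_\mu(x+\la)$ is divisible by the polynomial $p$ attached to $\la$ and $\la+\mu$. By \eqref{eq:wall},
\begin{equation}\label{eq:shift}
\Theta_\gamma\big(\varphi(x-\mu)\big)=z^{|\mu|}\,\Theta_\gamma(\varphi)\qquad\text{for }\varphi\in E_\mu\mathcal P .
\end{equation}

For $a\in\cA^{-d}$ and $b\in\cA^d$, put $\varphi_\mu=a_\mu(x)b_{-\mu}(x+\mu)$, where $|\mu|=-d$. Then $(ab)_0=\sum\varphi_\mu(x)$ and $(ba)_0=\sum\varphi_\mu(x-\mu)$. By Lemma \ref{lem:poles}, $\varphi_\mu\in E_\mu\mathcal P$. So \eqref{eq:shift} gives the first claim.

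For a splitting with indicator $\omega$, we have
\[
\frac{\zeta_\omega}{\se}=\frac{E_\omega}{\se(x')\,\se(x'')\prod_{\langle\alpha,\omega\rangle>0}(-\alpha)(\alpha+1)} ,
\]
and the substitution $x\mapsto x-\omega$ turns this into $\zeta_{-\omega}/\se$. Applying \eqref{eq:shift} to $\varphi=a(x'+1)m(x'')\zeta_\omega/\se$ gives the second claim.
\end{proof}

\subsection{Nondegeneracy}

\begin{lemma}\label{lem:indep}
If $\gamma_1,\dots,\gamma_r\in\GZ$ restrict to a basis of $H^*_\sF(X)$, then the functionals $\Theta_{\gamma_j}|_\GZ$ are linearly independent over $\K[[z]]$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Terms of $\Theta_\gamma(\tau)$ with $\la$ in one $W$-orbit are equal. The term $\la$ depends on a finite jet of $\tau$ at points of the form $\la+(\text{linear in }f)$. For different dominant $\la$, these points lie in different $W$-orbits. On those belonging to one $\la$, the map $\mathfrak t/W_\la\to\mathfrak t/W$ is injective and \'etale. So a linear relation splits into separate relations for each $\la$ and each power of $z$. It therefore suffices to prove that if $\gamma\in\K[x]^W$ satisfies
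\begin{equation}\label{eq:orth}
\int_\la\gamma\,\Delta^2g=0\qquad\text{for all }\la\text{ and all }g\in\C[x]^{W_\la},
\end{equation}
then $\gamma=0$ in $H^*_\sF(X)\otimes\K$. From now on all cohomology is tensored with $\K$.

\emph{Step 2.} The moment map sends $L_\la$ to $\mathfrak g^{\la>0}$. Let $C_\la\subset L_\la^{\rm st}/P_\la$ be its zero locus, with the corresponding virtual class, and let $\pi\colon C_\la\to X$ be the projection. Martin's formula, in its equivariant form \cite{Ma,HP}, states that $\int_Yg=|W|^{-1}\int_{\bM\git T}g\prod_\alpha\alpha$. Apply it, $\bT$-equivariantly, to a class pushed forward from $L_\la^{\rm st}/P_\la$. This gives
\[
\int_{L^{\rm st}_\la/P_\la}g=\frac1{|W_\la|}\int_{L_\la\git T}g\prod_{\langle\alpha,\la\rangle\geqslant0}\alpha .
\]
Both spaces have proper $\sF$-fixed loci, so the identity also holds $\sF$-equivariantly. Inserting the Euler class of $\mathfrak g^{\la>0}$, we see that \eqref{eq:orth} means $\int_{[C_\la]^{\rm vir}}\gamma g=0$.

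\emph{Step 3.} Let $\C^\times$ scale $\bN^*$. For a point of $X$ with underlying space $V$, let $U_j\subset V$ be the span of the images of paths from $\infty$ that use at most $j$ arrows from $\bN^*$. The limit of the point at $0\in\C$ is the associated graded of $U_\bullet$.

Let $X_\la$ be the part of the fixed locus where this grading has type $\la$, and let $X_\la^+$ be its attracting set. It is an affine bundle over $X_\la$. On it, $\sum_j\operatorname{codim}U_j=\|\la\|$. By semicontinuity, $X_{\leqslant k}=\bigcup_{\|\la\|\leqslant k}X^+_\la$ is open, and each $X_\la^+$ with $\|\la\|=k$ is closed in it.

At a point of $C_\la$, with its filtration $V^{\geqslant j}$, stability gives $U_j+V^{>j}=V$. So $\pi(C_\la)\subset X_{\leqslant\|\la\|}$. A point maps outside $X_{\leqslant\|\la\|-1}$ only if all these sums are direct. In that case the spaces $U_j\cap V^{\geqslant j}$ grade the representation, so the point lies in $X_\la\subset C_\la$.

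At such a point $d\mu$ is surjective and graded. Hence $C_\la$ is cut out transversally there, and its tangent space is the nonpositive weight part of $TX$. Thus $\pi$ meets $X_\la^+$ transversally, exactly along $X_\la$.

\emph{Step 4.} Suppose $\gamma|_X\ne0$, and take the least $k$ with $\gamma|_{X_{\leqslant k}}\neq0$. This restriction is a sum of pushforwards of classes $\eta_\la\in H^*_\sF(X_\la^+)=H^*_\sF(X_\la)$ with $\|\la\|=k$. By Steps 2 and 3, $\int_{X_\la}\eta_\la g=0$ for all $g\in\C[x]^{W_\la}$.

These $g$ span $H^*_\sF(X_\la)$, by Kirwan surjectivity for $X$ and the localization theorem. The localized Poincar\'e pairing is nondegenerate, so every $\eta_\la$ vanishes. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:global}(b)}

At $q=h=1$, the completion of $Q^{\rat}$ is free of rank $r$. By Lemmas \ref{lem:traces} and \ref{lem:indep}, the $\Theta_{\gamma_j}$ are jointly injective on it, and they are also graded traces. So a homogeneous element of $\GZ[[z]]$ that vanishes in $\GrTr(\cA)$ vanishes in $Q^{\PSZ}_{q=h}$ at $h=1$. By homogeneity and freeness, it vanishes there for variable $h$ too.

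By \eqref{eq:tri}, $\GZ[[z]]\to\GrTr(\cA)$ is onto. We obtain a surjection $\GrTr(\cA)\to Q^{\PSZ}_{q=h}$. By \eqref{eq:tri}, Theorem \ref{thm:hikita} and Nakayama's lemma, the source has $r$ generators over $\C[f,h][[z]]$. The target is free of rank $r$, so the surjection is an isomorphism. \qed

\section{Proof of Theorem \ref{thm:global}(a)}\label{sec:global}

All objects are graded, so inverting $h$ is equivalent to setting $h=1$.

\subsection{A local-to-global principle}

An \emph{orbit} $O$ is a fiber of the map $\operatorname{Spec}\GZ\to T/W\times\operatorname{Spec}\C[f]$ given on points by $x\mapsto e^{2\pi ix}$. Let $(Z,\fm_Z)$ be the completed local ring of the target at the image of $O$. For $y\in O$, the completion $\GZ_y$ is finite free over $Z$, by Chevalley's theorem. For an $\GZ$-module $F$, put $F_y=F\otimes_\GZ\GZ_y$ and $F_O=\bigoplus_{y\in O}F_y$.

Let $\cO_k$ be the image of the map
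\[
\GZ\otimes_{\C[f]}\GZ\to\prod_{\la\in\Z^n\cap[-k,k]^n}\C[x,f],\qquad g\otimes g'\mapsto g(x)g'(x+\la).
\]
It is finite free over each copy of $\GZ$. To see this, consider the variety of lattices $\varpi^kL_0\subset L\subset\varpi^{-k}L_0$ in the affine Grassmannian of $G$. Its $G\times\C^\times$-equivariant cohomology is free and embeds in that of the fixed points. At $h=1$ it is generated by the Chern classes of $L_0/\varpi L_0$ and $L/\varpi L$ \cite[Theorem 1]{BF}. So, after adjoining $f$, it equals $\cO_k$.

Call a $\C[f]$-linear map $R\colon E\to F$ of $\GZ$-modules a \emph{difference operator} if, for each $e\in E$, the map $g\otimes g'\mapsto gR(g'e)$ factors through some $\cO_k$. Difference operators are closed under composition, because $\cO_k\otimes_\GZ\cO_l$ is torsion free. Let
\[
\Diff(F)=\varinjlim_k\Hom_\GZ(\cO_k,F)
\]
be the space of difference operators $\GZ\to F$. It is an exact functor of $F$, and $\GZ$ acts on it by precomposition.

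For $k\gg0$, the completion of $\cO_k$ at $(y,y')\in O\times O$ is $\GZ_y\otimes_Z\GZ_{y'}$, because both rings are reduced and have the same branches. Hence
\begin{equation}\label{eq:diff}
\Diff(F)_{y'}=\Hom_Z(\GZ_{y'},F_O).
\end{equation}
A difference operator $R$ therefore extends by continuity to a $Z$-linear map $R_O\colon E_O\to F_O$, namely $E_{y'}\to\Diff(F)_{y'}$ followed by evaluation at $1$. This is compatible with composition.

\begin{lemma}\label{lem:locglob}
For $\nu=1,2$, let $R_\nu\colon E_\nu\to F_\nu$ be difference operators, and let $i_\nu\colon F_0\to F_\nu$ be $\GZ$-linear maps from a free module. Suppose that, for every orbit $O$, the two maps $F_{0,O}\to\coker R_{\nu,O}$ are surjective with the same kernel. Then so are the two maps $F_0\to\coker R_\nu$.
\end{lemma}

\begin{proof}
We may assume that $E_\nu$ and $F_\nu$ are free. Indeed, choose free covers, lift $R_\nu$ using the exactness of $\Diff$, and add generators of the kernel of the cover of $F_\nu$ to $E_\nu$. No cokernel changes.

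We use the following observation. If a difference operator $D$ with free source satisfies $\im D_O\subset\im R_O$ for all $O$, then $D=R\kappa$ for a difference operator $\kappa$. It suffices to treat the source $\GZ$. By \eqref{eq:diff} and the freeness of $\GZ_{y'}$ over $Z$, the class of $D$ in $\Diff(F)/R\Diff(E)$ vanishes in every completion. So it vanishes.

By the observation, $\mathrm{id}=i_1\rho+R_1\kappa$ for some difference operators $\rho\colon F_1\to F_0$ and $\kappa$. The operators $\rho R_1$ and $\mathrm{id}-\rho i_1$ have local images in the local kernels for $\nu=1$, hence in those for $\nu=2$. By the observation again, their composites with $i_2$ take values in $\im R_2$. If $i_1\tau=R_1e$, then
\begin{equation}\label{eq:rho}
\tau=(\mathrm{id}-\rho i_1)\tau+\rho R_1e ,
\end{equation}
so $i_2\tau\in\im R_2$. The lemma follows by symmetry.
\end{proof}

\subsection{Local solutions}

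We apply the lemma to $F_0=\GZ[z]$ and the difference operators
\begin{align*}
R_1&\colon\textstyle\bigoplus_{d\neq0}\cS_d\otimes\cN_{\dv-d}[z]\to\cN_\dv[z],& a\otimes m&\mapsto m\star a-z^dSa\star m,\\
R_2&\colon\textstyle\bigoplus_{d\in\mathbb N^I}\cA^{-d}\otimes\cA^d[z]\to\cA^0[z],& a\otimes b&\mapsto ab-z^dba .
\end{align*}
In the first source, $\GZ$ acts by multiplication in the variables $x'\sqcup x''$. In the second, it acts on the left of the first factor.

Fix $O$. Completing $\cA\subset\Diff(\GZ)$ on both sides gives $\cA_O=\bigoplus_{y,y'}\cA_{y,y'}$, where $\cA_{y,y'}\subset\Hom_Z(\GZ_{y'},\GZ_y)$ is finite over $Z$. For $y\ne y'$, commutators with $\GZ$ fill out $\cA^0_{y,y'}$. So $\im R_{2,O}$ is the $\C[z]$-span of these off-diagonal parts and of the elements $ab-z^dba$ with $a\in\cA^{-d}_{y,y'}$, $b\in\cA^d_{y',y}$.

Both $R_{\nu,O}$ are homogeneous when $z^e$ times an element at $y$ is given degree $e+|y|$. A \emph{local solution} is a homogeneous functional on $\coker R_{\nu,O}$ that is $\fm_Z$-adically continuous on each finitely generated $Z$-submodule. Local solutions separate elements of this cokernel, because maps to the injective hull of $Z/\fm_Z$ do. So it suffices to prove the following.

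\begin{proposition}\label{prop:local}
Let $\{\nu,\bar\nu\}=\{1,2\}$ and let $\psi$ be a local solution for $R_\nu$.

(a) If $\psi i_\nu=0$, then $\psi=0$.

(b) If $\tau\in F_{0,O}$ and $i_{\bar\nu}\tau\in\im R_{\bar\nu,O}$, then $\psi(i_\nu\tau)=0$.
\end{proposition}

\subsection{Cutting off an orbit}

\begin{proof}[Proof of Proposition \ref{prop:local}]
\emph{Step 1.} Let $P$ be a monic polynomial in one variable. Add $\deg P$ framing arrows at each vertex, and specialize their flavor parameters so that the new weights at $x_a$ multiply to $P(x_a)$. Objects of the enlarged theory carry primes. For a set $x'$ of variables, put $P(x')=\prod_{x_a\in x'}P(x_a)$.

We have $\cA'\subset\cA$. The generators $M_{\omega,g}$ with $\omega\geqslant0$ are unchanged, and $M'_{-\omega,g}=M_{-\omega,gP(x')}$, where $\omega$ is the indicator of $x'$.

Restriction to the locus where the new arrows and their opposites vanish gives a map $\cN'\to\cN$, induced by the identity on polynomials. Pullback followed by pushforward through the locus where only the new arrows vanish gives a map in the other direction, $m\mapsto P(x)m$. So $\cN'\to\cN$ is an isomorphism wherever $P(x)\neq0$. By the formula for $\zeta$, and because $q=h$, it sends $R_1'(a\otimes m)$ to $R_1(P(x')a\otimes m)$.

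\emph{Step 2.} For a large number $L$, let $B\subset O$ be the finite set of points whose coordinates all satisfy $|\operatorname{Re}x_a|\leqslant L$. Let $\psi^B$ agree with $\psi$ at the points of $B$ and vanish at the others. By continuity and homogeneity, $\psi^B$ kills $\fm_Z^sF_{\nu,O}$ and $\fm^NF_{\nu,O}$ for some $s$ and $N$.

Take the roots of $P$ to be the numbers $\xi$ that are congruent modulo $\Z$ to a coordinate of $O$ and satisfy $L-1\leqslant|\operatorname{Re}\xi|\leqslant L+1$. Take their multiplicity so large that $P(x_a)$ lies in the ideal generated by $\fm_Z^s$ at each point over $O$ where it vanishes.

We claim that $\psi^B$ pulls back to a local solution for $R'_\nu$. Only relations joining a point of $B$ to a point outside $B$ need checking.

For $\nu=1$, the two points are $y$ and $y-\omega$. Some coordinate in $x'$ crosses the boundary of the strip, so $P(x')$ vanishes at $y$. Then $\psi^B$ kills both terms of the relation.

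For $\nu=2$, expand $ab$ and $ba$ into products of local components of generators of $\cA'$. Each product follows a closed path in $O$ that meets both $B$ and its complement. So either the number of coordinates with real part $>L$, or the number with real part $<-L$, varies along the path. Since the path is closed, at some step a lowering generator moves a coordinate across the boundary of the strip. That step contributes a factor from $\fm_Z^s$, and $\psi^B$ again kills both terms.

\emph{Step 3.} Replace the modules of the enlarged theory by free ones, as before. Modulo $\fm$, and omitting the summand $d=0$, each map $(i_\sigma,R'_\sigma)$ is $\GZ$-linear. It is surjective, by Lemma \ref{lem:N} with Kirwan surjectivity for $\sigma=1$, and by \eqref{eq:tri} for $\sigma=2$. Choose a linear splitting and correct it by a finite geometric series. This gives difference operators with
\[
\mathrm{id}\equiv i_\sigma\rho_\sigma+R'_\sigma\kappa_\sigma\pmod{\fm^N},\qquad\sigma=1,2 .
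\]
In particular, if $\psi i_\nu=0$, then $\psi^B$ vanishes on $F'_{\nu,O}$.

By Step 2, the functional $\tau\mapsto\sum_{y\in B}\psi(i_\nu\tau_y)$ on $F_0$ kills the kernel of $F_0\to(\coker R'_\nu)/\fm^N$. By Theorem \ref{thm:global}(b) for the enlarged framing, this is also the kernel for $\bar\nu$. So the functional kills the images of $\rho_{\bar\nu}R'_{\bar\nu}$ and $\mathrm{id}-\rho_{\bar\nu}i_{\bar\nu}$. By continuity and the Chinese remainder theorem, $\psi^Bi_\nu$ kills the images of their local extensions. As in \eqref{eq:rho}, we conclude that $\psi^B(i_\nu\tau)=0$ whenever $i_{\bar\nu}\tau\in\im R'_{\bar\nu,O}$.

\emph{Step 4.} An element of $F_{\nu,O}$, or an expression of $i_{\bar\nu}\tau$ as a sum of relations, involves finitely many points of $O$. By Step 1, for $L$ large, the primed and unprimed modules and relations agree at these points, whatever the multiplicity in $P$. For $\cA_{y,y'}$ we use that it is spanned over $Z$ by finitely many products of local components of generators. Also $\psi^B=\psi$ at these points. So (a) and (b) follow from Step 3.
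\end{proof}

Lemma \ref{lem:locglob} now gives Theorem \ref{thm:global}(a). The resulting isomorphism is $D$-linear, because both surjections from $\GZ[z]$ are. \qed

\section{Proof of Theorem \ref{thm:traces} and examples}\label{sec:traces}

Specialize $h=1$ and $f$, and fix $t$. Put
\[
\fn^t=\bigoplus_{t^\beta=1}\fn_\beta,\qquad\Omega=\sum_{t^\beta=1}\Omega_\beta .
\]

\subsection{Positivity of the residue}

\begin{lemma}\label{lem:positive}
(a) The eigenvalues of $\Omega$ on $\sB_\dv$ are nonnegative integers, and $\Omega(\sB_\dv)=[\fn^t,\sB]_\dv$.

(b) If a positive real root $\beta$ of $\Gamma$ has $t^\beta=1$ and $(\beta,\hat\dv)>0$, then $[\fn^t,\sB]_\dv=\sB_\dv$.

(c) If there is no such root and $\sB_\dv\ne0$, then $H_k(\fn^t,\sB)_\dv=0$ for $k>0$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $\fl=\fn^t\ltimes\sB$, and keep only the component of $\delta$ in $\Lambda^2\fl$. Then \eqref{eq:cocycle} still holds for $a\in\fn^t$ and $b\in\fl$. We work with wedge products that have at most one factor from $\sB$.

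Let $\partial$ be the Chevalley--Eilenberg differential, with $\partial(a\wedge b)=[a,b]$. Extend $\delta$ to an odd derivation, and put $\Box=\partial\delta+\delta\partial$. On $\fl$, the operator $\Box=\partial\delta$ extends $\Omega$. In general,
\begin{equation}\label{eq:box}
\Box(b_1\wedge\dots\wedge b_k)=\sum_jb_1\wedge\dots\wedge\Box b_j\wedge\dots\wedge b_k-\sum_{j<j'}(|b_j|,|b_{j'}|)\,b_1\wedge\dots\wedge b_k .
\end{equation}
For $k=2$ this is \eqref{eq:cocycle}. The general case follows because $\Box$ is a differential operator of order at most two. Since $\Box$ commutes with $\partial$,
\begin{equation}\label{eq:boxbr}
\Box[a,b]=[\Box a,b]+[a,\Box b]-(|a|,|b|)[a,b].
\end{equation}

\emph{Step 2.} Let $e$ span $\fn^t_\beta$ for a real root $\beta$. For $b\in\sB$, let $e\wedge e^-(b)$ be the component of $\delta b$ with a factor of degree $\beta$. By \eqref{eq:cocycle},
\[
[\ad_e,e^-]\,b=(\beta,|b|)\,b .
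\]
So $\mathfrak{sl}_2$ acts on $\bigoplus_k\sB_{\dv+k\beta}$. This space is finite dimensional, because every root $\gamma$ has $(\gamma,\gamma)\leqslant2$. If $l=(\beta,\hat\dv)>0$, then $\ad_e^{\,l}\colon\sB_{\dv-l\beta}\to\sB_\dv$ is bijective. This proves (b).

\emph{Step 3.} By \eqref{eq:cocycle}, $\delta$ preserves the filtration by the lower central series of $\fl$. To compute eigenvalues of $\Box$ we pass to the associated graded. Then $\fl$ has a minimal set of homogeneous generators, all killed by $\delta$. Call a generator real or imaginary if it lies in $\fn^t$ and its degree is a root of that kind, and framed if it lies in $\sB$.

A real generator $e$ of degree $\beta$ pairs nonpositively with every other generator $b$. Indeed, Step 2 applies equally to $\bigoplus_k\fl_{|b|+k\beta}$, and $b$ is a lowest weight vector there.

An imaginary generator pairs nonpositively with every imaginary or framed generator, itself included. Indeed, the Weyl group of $\Gamma$ moves its degree into the fundamental region, where it pairs nonpositively with all simple roots of $\widehat\Gamma$ \cite{Kac}. This group keeps positive imaginary roots and framed roots positive.

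Take a wedge product of Lie monomials in generators of degrees $\beta_1,\dots,\beta_k$, with $\sum\beta_j=\hat\dv$. Exactly one generator is framed. By \eqref{eq:box} and \eqref{eq:boxbr}, $\Box$ acts on the product by
\[
c=-\sum_{j<j'}(\beta_j,\beta_{j'})=\tfrac12\sum_j(\beta_j,\beta_j-\hat\dv).
\]

\emph{Step 4.} We prove (a) by induction on $\dv$, and may assume $\sB_\dv\neq0$. Suppose first that a real generator $e$ of degree $\beta$ has $l=(\beta,\hat\dv)>0$. By \eqref{eq:boxbr}, $\Omega\ad_e^{\,l}=\ad_e^{\,l}(\Omega+l)$ on $\sB_{\dv-l\beta}$. So the eigenvalues on $\sB_\dv$ are positive integers, and (a) holds.

Now suppose that there is no such generator. In the last sum for $c$, real generators contribute at least $2$, and the others contribute at least $0$ by Step 3. So $c\geqslant0$.

We claim that $c>0$ if $k\geqslant2$. Otherwise no real generator occurs, and some imaginary $\beta=\beta_j$ has $(\beta,\hat\dv-\beta)=0$. Move $\beta$ into the fundamental region as in Step 3. Then $\hat\dv-\beta$ stays nonnegative. Every vertex outside the support of $\beta$ and adjacent to it pairs negatively with $\beta$, so it is not in the support of $\hat\dv$. That support contains $\infty$, hence is disconnected. This is impossible, because $\hat\dv$ is a root.

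So $\Box$ is invertible on $(\Lambda^k\fn^t\otimes\sB)_\dv$ for $k>0$. It is also homotopic to zero, which proves (c). Finally, $\partial\Box=\Omega\partial$ gives $[\fn^t,\sB]_\dv\subset\Omega(\sB_\dv)$, and the opposite inclusion holds by definition.
\end{proof}

\subsection{The fibers of $Q^{\rat}$}

Let $\mathbb L\supset\C$ be a field and $q\in\mathbb L^\times$. Call a functional $\ell\colon\cN_\dv\to\mathbb L$, extended $\mathbb L$-linearly, \emph{cyclic} if
\[
\ell(m\star a)=t^d\,\ell(Sa\star m)\qquad\text{for all }a\in\cS_d,\ m\in\cN_{\dv-d}.
\]
By \eqref{eq:comm}, a cyclic functional kills $[\fn^t,\sB]_\dv$.

\begin{proposition}\label{prop:fiber}
For $\mathbb L=\C$ and $q=1$, every functional $\ell_0$ on $\sB_\dv/[\fn^t,\sB]_\dv$ extends uniquely to a cyclic functional.
\end{proposition}

\begin{proof}
\emph{Step 1: uniqueness.} For any $\mathbb L$ and $q$ and any cyclic $\ell$, put
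\[
\psi(m)=\ell\big(e^{\sum_i\epsilon_ic_i/q}\,m\big)\in\mathbb L[[\epsilon]].
\]
Then $\psi$ kills the relations \eqref{eq:Q} with $z_i=t_ie^{\epsilon_i}$, and $q\partial_{\epsilon_i}\psi(m)=\psi(c_im)$. By Proposition \ref{prop:Q}(b), on $\sB_\dv$ we have
\[
q\sum_i\epsilon_i\partial_{\epsilon_i}\psi=\psi\circ\Big(\sum_i\epsilon_iC_i+\sum_\beta\frac{\beta\cdot\epsilon}{1-t^\beta e^{\beta\cdot\epsilon}}\,\Omega_\beta\Big).
\]
The operator in brackets is a power series $-\Omega+K_1+K_2+\cdots$, with $K_j$ homogeneous of degree $j$ in $\epsilon$. So the homogeneous components of $\psi|_{\sB_\dv}$ satisfy
\begin{equation}\label{eq:rec}
\psi_k\circ(kq+\Omega)=\sum_{j<k}\psi_j\circ K_{k-j}.
\end{equation}
At $q=1$, the operator $kq+\Omega$ is invertible for $k\geqslant1$, by Lemma \ref{lem:positive}(a). So $\ell|_{\sB_\dv}$ determines $\psi|_{\sB_\dv}$. By Proposition \ref{prop:Q}(b), this determines $\psi$ and hence $\ell$.

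\emph{Step 2: existence near $q=\infty$.} Take $\mathbb L=\C((s))$ and $q=s^{-2}$. Form the Rees objects $\cS_s=\bigoplus s^kP_k\cS$ and $\cN_s=\bigoplus s^kP_k\cN$. Let $\sigma$ be the automorphism equal to $t^dS$ in degree $d$. For $a\in\fn_d$,
\[
\sigma\big(s(s^2u)^ka\big)=t^d\,s\,(s^2u+\|d\|)^ka ,
\]
so $\sigma$ preserves $\cS_s$.

Consider the Hochschild complex of $\cS_s$ over $\C[s]$ with coefficients in $\cN_s$, the left action being twisted by $\sigma$. Antisymmetrization maps to it the Chevalley--Eilenberg complex of the $\sigma$-fixed Lie subalgebra $s\fn^t[s]$ with coefficients in $\sB[s]$. Both complexes are free over $\C[s]$.

Modulo $s$, the source is $\Lambda^\bullet\fn^t\otimes\sB$ with zero differential. By (H1) and Lemma \ref{lem:N}, the homology of the target modulo $s$ is that of the Koszul complex of the linear map $1-\sigma$ on $\fn[u]$, tensored with $\sB$. On $\fn_d[u]$ this map is
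\[
g(u)\mapsto g(u)-t^dg(u+\|d\|).
\]
So $1-\sigma$ is surjective with kernel $\fn^t$, and the homology is $\Lambda^\bullet\fn^t\otimes\sB$.

Thus antisymmetrization is a quasi-isomorphism modulo $s$, and therefore modulo every power of $s$. Looking at $H_0$, we see that $\ell_0$ extends to a map $\cN_{s,\dv}\to\C[[s]]$ killing the twisted commutators. Inverting $s$ gives a cyclic functional $\ell\colon\cN_\dv\to\mathbb L$.

\emph{Step 3: specialization.} Let $\mathbb O\subset\mathbb L$ be the localization of $\C[q]$ at $q=1$. By \eqref{eq:rec} and Lemma \ref{lem:positive}(a), $\psi(\sB_\dv)\subset\mathbb O[[\epsilon]]$. For any $m\in\cN_\dv$, Proposition \ref{prop:Q}(b) gives a nonzero $p\in\C[[\epsilon]]$ with $p\,\psi(m)\in\mathbb O[[\epsilon]]$. Multiplication by $p$ is injective on $(\mathbb L/\mathbb O)[[\epsilon]]$, so $\psi(m)\in\mathbb O[[\epsilon]]$. Hence $\ell$ takes values in $\mathbb O$, and we may set $q=1$.
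\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:traces}]
A twisted trace kills commutators with the $c_i$, so it vanishes on $\cA_f^d$ for $d\ne0$. It suffices to impose the trace identity on generators, and their degrees lie in $\pm\mathbb N^I$. Hence $t$-twisted traces are the functionals on the fiber of $\GrTr^{\rat}(\cA_f)$ at $z=t$. By Theorem \ref{thm:global}(a), they are the cyclic functionals at $q=1$. Proposition \ref{prop:fiber} and Lemma \ref{lem:positive}(a) give the first assertion.

The vanishing follows from Lemma \ref{lem:N} and Lemma \ref{lem:positive}(b). In the remaining case, Lemma \ref{lem:positive}(c) shows that the dimension is the Euler characteristic of $(\Lambda^\bullet\fn^t\otimes\sB)_\dv$. This is the coefficient of $y^\dv$ in \eqref{eq:count}.
\end{proof}

\subsection{Explicit examples}

\begin{example}
Let $\Gamma$ be of type ADE, with any framing. The sum $\bigoplus_{\dv'}H^*(X(\dv',\dw))$ is a finite-dimensional $\mathfrak g_\Gamma$-module \cite{Nak}. Let $\mathfrak g_\Gamma^t$ be the centralizer of $t$, viewed as an element of the adjoint torus. By Theorem \ref{thm:traces} and the Weyl character formula, the dimension of the space of $t$-twisted traces is the multiplicity in this module of the irreducible $\mathfrak g^t_\Gamma$-module of highest weight $\sum_i\dw_i\omega_i-\sum_i\dv_i\alpha_i$. It is zero if this weight is not dominant for $\mathfrak g_\Gamma^t$.

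For $\Gamma=A_1$, $\dv=1$ and $\dw\geqslant1$, we get $\dw$ for $t\ne1$ and $\dw-1$ for $t=1$, in agreement with \cite{EKRS}.
\end{example}

\begin{example}
For the Jordan quiver with $\dv=n$ and $\dw=l\geqslant1$, the algebra $\cA_f$ is a spherical rational Cherednik algebra of $G(l,1,n)$; see \cite[\S3.2]{DKK}. There are no real roots, and $A_k(1)=1$ for all $k\geqslant1$. So, for all values of the parameters, the dimension of the space of $t$-twisted traces is the coefficient of $y^n$ in
\[
\prod_{k\geqslant1}(1-y^k)^{-l}\prod_{k\geqslant1,\ t^k=1}(1-y^k).
\]
\end{example}

\end{document}
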